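\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=30mm]{geometry}
\usepackage{hyperref}

\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\Fp{\mathbb{F}_p}
\newcommand\m{\mathfrak{m}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fb{\mathfrak{b}}
\newcommand\fr{\mathfrak{r}}
\newcommand\cL{\mathcal{L}}
\newcommand\cM{\mathcal{M}}
\renewcommand\H{\mathrm{H}}
\newcommand\GL{\mathrm{GL}}
\newcommand\SL{\mathrm{SL}}
\newcommand\Gal{\mathrm{Gal}}
\newcommand\Hom{\mathrm{Hom}}
\newcommand\Sel{\mathrm{Sel}}
\newcommand\Fr{\mathrm{Fr}}
\newcommand\lk{\mathrm{lk}}
\newcommand\diag{\mathrm{diag}}
\newcommand\rb{\bar{\rho}}
\newcommand\eps{\epsilon}
\newcommand\co{\colon\thinspace}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
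\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{examples}[theorem]{Examples}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{abstract}
Calegari and Mazur conjectured that a finitely ramified, irreducible, nearly ordinary two-dimensional Galois representation can deform in a rational direction of weight space only if it is dihedral or arises, up to twist, by base change. We disprove this over every Galois number field which is not totally real, for every completely split prime $p\ge 7$. Every rational direction occurs, including the parallel one. The proof rests on an approximation theorem, showing that the local characters at $p$ of a nearly ordinary family can be prescribed to any finite order. For suitable fields, the counterexamples are de Rham at a proportion of the $p$-adic places arbitrarily close to $1$. The restriction of the conjecture to geometric representations remains open.
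\end{abstract}

\title[Weights of nearly ordinary families]{Weights of nearly ordinary families, and counterexamples to a conjecture of Calegari and Mazur}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section*{Introduction}

In \cite{CM}, Calegari and Mazur studied how nearly ordinary families of two-dimensional Galois representations lie over weight space. Let $K$ be a number field of degree $d=r_1+2r_2$ in which $p$ splits completely. With the determinant fixed, weight space has dimension $d$, whereas a family of odd representations is expected to have dimension $r_1+r_2$. When $K$ is not totally real, there is thus no evident reason for a family to move in a rational direction. They call a first-order deformation \emph{infinitesimally classical} if its weight does so, and propose the following.

\begin{conjecture*}[{\cite[Conjecture 1.3]{CM}}]
Let $K/\Q$ be Galois, with $p$ completely split in $K$, and let $E$ be a $p$-adic field. If $\rho\co G_K\to\GL_2(E)$ is continuous, irreducible, nearly ordinary and finitely ramified, and has an infinitesimally classical deformation, then one of the following holds:
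\begin{enumerate}
\item some twist of $\rho$ descends to an odd representation over a totally real field, or descends to a field with a real place at which it is even;
\item $\rho$ has dihedral projective image, and satisfies a further CM condition.
\end{enumerate}
\end{conjecture*}

They prove this for Artin representations, assuming a strengthening of Leopoldt's conjecture \cite[Theorem 1.2]{CM}. As unconditional evidence, they construct families over imaginary quadratic fields with only finitely many points of parallel weight \cite[Theorem 1.5]{CM}. The purpose of this paper is to show that the conjecture is false. The following is contained in Corollary \ref{maincor}.

\begin{theorem*}
Let $K/\Q$ be Galois and not totally real, let $p\ge 7$ split completely in $K$, and let $w\in\Q^d$ be non-zero. There is a finitely ramified, nearly ordinary representation $\rho\co G_K\to\GL_2(\Z_p)$, with image containing $\SL_2(\Z_p)$, which has a first-order deformation of infinitesimal weight $w$ and satisfies neither \textup{(1)} nor \textup{(2)}.
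\end{theorem*}

The scope of this should be made clear. The conjecture imposes no condition from $p$-adic Hodge theory, and we use that freedom. Our representations can be made de Rham at most of the $p$-adic places (Examples \ref{finalex}), but we do not expect them to be geometric. Geometric representations are the main motivation of \cite{CM}, and we do not decide the conjecture for them. Nor do we decide its consequence that families of parallel weight are CM or base change. What we show is that neither statement can follow from an infinitesimal principle valid at all points of a family.

Section \ref{defsn} sets up the deformation problems, using Ramakrishna's auxiliary primes \cite{Ram} in the formulation of Taylor \cite{Tay}. In Section \ref{auxsn}, we place a given representation modulo $p^n$ in a smooth family, by the method of \cite{KR}. These two sections are adaptations of standard material.

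Section \ref{linksn} proves the approximation result, Theorem \ref{approxthm}: modulo any power of the maximal ideal of $\Z_p[[x_1,\dots,x_{r_1+r_2}]]$, the local characters at $p$ of a family can be chosen at will. Prescribing local behaviour modulo $p^n$ by means of pairs of auxiliary primes and a pigeonhole argument is an idea of Khare, Larsen and Ramakrishna \cite{KLR}, extended to reductive groups in \cite{FKP}. Here we need it for a whole family, with the deformation ring staying smooth of the same dimension. Poitou--Tate duality expresses the effect of new primes through a matrix of linking numbers. Since the adjoint representation differs from its dual by a Tate twist, the off-diagonal entries can be chosen independently, and this compensates for our lack of control over the diagonal.

The counterexamples are constructed in Section \ref{classicalsn}. Tangency to a given direction imposes $r_2$ conditions on a family of dimension $r_1+r_2$. We prescribe the $2$-jet of the weight map so that these conditions are transverse, and then solve them exactly by Hensel's lemma.

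\smallskip\paragraph{\it Notation and terminology}
Throughout, $K$ is a number field of signature $(r_1,r_2)$, not necessarily Galois, with $d:=r_1+2r_2$ and $r:=r_1+r_2$. The prime $p\ge7$ splits completely in $K$, and $S_p$ is the set of the $d$ places above it. We write $D_v\supset I_v$ for decomposition and inertia groups, and $\Fr_v$ for arithmetic Frobenius. The cyclotomic character $\chi\co G_K\to\Z_p^{\times}$ is surjective, and $\omega$ denotes its reduction. A representation is \emph{odd} if every complex conjugation has determinant $-1$; this is vacuous when $r_1=0$.

A \emph{coefficient ring} $A$ is a complete Noetherian local $\Z_p$-algebra with residue field $\Fp$, and $\m_A$ is its maximal ideal. We set $\Lambda:=\Z_p[[x_1,\dots,x_r]]$ and $\m:=\m_{\Lambda}$. All representations and cochains are continuous.

\section{Nearly ordinary deformation problems}\label{defsn}

\subsection{Weights}

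\begin{definition}
A two-dimensional representation $\rho$ of $G_K$ is \emph{nearly ordinary} if for each $v\in S_p$ it is equipped with a $D_v$-stable direct summand of rank one. Write $\psi_v(\rho)$ for the character of $D_v$ on this line divided by the character on the quotient.

Let $\gamma_v$ be the element of the inertia subgroup of $D_v^{\mathrm{ab}}$ with $\chi(\gamma_v)=1+p$, and set $u_v(\rho):=\psi_v(\rho)(\gamma_v)$. For coefficients in $\Z_p$, $\Q_p$ or $\Q_p[\eps]/\eps^2$, the \emph{weight} at $v$ is
\[
k_v(\rho):=\log u_v(\rho)/\log(1+p).
\]
\end{definition}

\begin{definition}
Given a nearly ordinary $\rho\co G_K\to\GL_2(\Z_p)$, a \emph{first-order deformation} is a finitely ramified lift $\rho_{\eps}$ to $\Q_p[\eps]/\eps^2$ with the same determinant, together with stable lifts of the chosen lines. Its \emph{infinitesimal weight} is the vector $w\in\Q_p^{S_p}$ with $k_v(\rho_{\eps})=k_v(\rho)+\eps w_v$. It is \emph{infinitesimally classical} if $w$ spans a line defined over $\Q$.
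\end{definition}

Rescaling $\eps$ rescales $w$, so only the line spanned by $w$ matters.

\begin{definition}\label{suitdef}
Say that a finitely ramified, nearly ordinary, odd representation $\rho_0\co G_K\to\GL_2(\Z_p)$, with reduction $\rb$, is \emph{suitable} if
\begin{enumerate}
\item $\rb(G_K)$ contains $\SL_2(\Fp)$;
\item $\psi_v(\rb)\notin\{1,\omega\}$ for all $v\in S_p$;
\item $\rho_0(I_v)$ is finite of order prime to $p$ for all finite $v\notin S_p$.
\end{enumerate}
\end{definition}

\begin{example}\label{ellex}
Suitable representations exist for all $K$ and $p$. By Deuring's theorem \cite[Theorems 4.1 and 4.2]{Wat}, there is an ordinary elliptic curve over $\Fp$ of trace $2$ whose endomorphism ring has discriminant $4-4p$. As $4-4p<-4$, its $j$-invariant $\bar{\jmath}$ is neither $0$ nor $1728$. For an integer $j$ lifting $\bar{\jmath}$, the curve
\[
E_j\co\quad y^2+xy=x^3-\frac{36}{j-1728}x-\frac{1}{j-1728}
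\]
has invariant $j$, and has good ordinary reduction at $p$ with $a_p=\pm2$.

The geometric monodromy of this family on $p$-torsion is $\SL_2(\Fp)$. By Hilbert irreducibility over $K$, the Tate module $\rho_0:=T_pE_j|_{G_K}$ therefore satisfies (1) for all integers $j$ outside a set of density zero. We have $\psi_v(\rb)=\omega\mu^{-2}$, with $\mu$ unramified and $\mu(\Fr_v)=\pm2$, which gives (2). Since $j$ is integral, $E_j$ has potentially good reduction everywhere, so inertia away from $p$ acts through groups of order dividing $24$, giving (3). Finally $\det\rho_0=\chi$, so $\rho_0$ is odd.
\end{example}

From now on we fix a suitable $\rho_0$, and set $\delta:=\det\rho_0$. A \emph{deformation} will mean a strict equivalence class of lifts of $\rb$ to a coefficient ring, with determinant $\delta$. Let $W$ be the adjoint representation of $\rb$ on matrices of trace zero, and let $W^*:=\Hom(W,\mu_p)\cong W(1)$. Both are absolutely irreducible. They are not isomorphic, since their determinants are $1$ and $\omega^3\neq1$.

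\subsection{Local conditions}

Fix $\sigma_0\in G_K$ with $\chi(\sigma_0)=2$.

\begin{definition}
An \emph{auxiliary prime} is a finite place $q\notin S_p$ at which $\rho_0$ is unramified, with a choice of decomposition group, such that
\[
Nq\equiv4 \bmod p,\qquad \rb(\Fr_q)=\bar{\delta}(\sigma_0)\,\diag(2,2^{-1}).
\]
If a deformation $\rho$ to $A$ is unramified at $q$, let $a,b$ be the eigenvalues of $\rho(\Fr_q)$ lifting these diagonal entries in order, and set
\[
x_q(\rho):=\frac{a}{b\,Nq}-1\in\m_A.
\]
\end{definition}

At such a prime, $W\cong\Fp(1)\oplus\Fp\oplus\Fp(-1)$. Since $4\not\equiv\pm1\bmod p$, both $\H^1(D_q,W)$ and $\H^1(D_q,W^*)$ are of the form $\H^1(D_q,\Fp)\oplus\H^1(D_q,\Fp(1))$. Each summand is a line, and the first consists of the unramified classes. We take co-ordinates $(X_q,Y_q)$ on $\H^1(D_q,W)$ and $(X_q^*,Y_q^*)$ on $\H^1(D_q,W^*)$ adapted to these decompositions, normalised as follows.

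Let $X\co W\to\Fp$ be the difference of the diagonal entries, and fix a non-zero $\Fr_q$-invariant linear form $X^*$ on $W^*$, the same for all $q$. On unramified classes, set $X_q(c):=X(c(\Fr_q))$ and $X^*_q(c'):=X^*(c'(\Fr_q))$. Then scale $Y_q$ and $Y_q^*$ so that the local Tate pairing is
\begin{equation}\label{paireq}
\langle c,c'\rangle_q=Y_q(c)X_q^*(c')+X_q(c)Y_q^*(c').
\end{equation}
If $\eps\in\m_A$ is killed by $\m_A$, and $\rho$ and $c$ are unramified at $q$, then
\begin{equation}\label{xeq}
x_q((1+\eps c)\rho)=x_q(\rho)+\eps X_q(c).
\end{equation}

\begin{definition}\label{typedef}
Given a finite set $Q$ of auxiliary primes, say that a deformation $\rho$ has \emph{type $Q$} if:
\begin{enumerate}
\item for $v\in S_p$, it has a $D_v$-stable line lifting that of $\rb$;
\item for $q\in Q$, the restriction $\rho|_{D_q}$ is strictly equivalent to $\left(\begin{smallmatrix}\eta\chi&*\\0&\eta\end{smallmatrix}\right)$, where $\eta$ is the unramified character with $\eta^2\chi=\delta$ lifting the lower entry of $\rb|_{D_q}$;
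\item at every other finite place, $\rho(I_v)\to\rb(I_v)$ is an isomorphism.
\end{enumerate}
\end{definition}

These are standard local deformation conditions \cite{Ram,Tay}. Each has a tangent space $L_v\subset\H^1(D_v,W)$: if $\rho$ satisfies the condition and $\eps\ne0$ is as above, then $(1+\eps c)\rho$ satisfies it exactly when $c\in L_v$.

\begin{lemma}\label{loclemma}
Each of these local conditions is formally smooth, and
\[
\dim L_v-\dim\H^0(D_v,W)=\begin{cases}2&v\in S_p,\\0&v\notin S_p.\end{cases}
\]
For $q\in Q$ we have $L_q=\ker X_q$. For $v\in S_p$, there is a surjection $\tau_v\co L_v\to\Hom(D_v,\Fp)$ with $\psi_v((1+\eps c)\rho)=(1+\eps\tau_v(c))\,\psi_v(\rho)$.
\end{lemma}
\begin{proof}
For $v\in S_p$, let $\fb\subset W$ be the stabiliser of the line, an extension of $\Fp$ by $\bar\psi:=\psi_v(\rb)$. As $\bar\psi\ne1$, we have $\H^0(D_v,W/\fb)=0$, so the lifted line is unique and $L_v=\H^1(D_v,\fb)$. As $\bar\psi\ne\omega$ and $K_v=\Q_p$, local duality gives $\H^2(D_v,\bar\psi)=\H^2(D_v,\Fp)=0$. Smoothness follows, and the Euler characteristic formula gives the dimension. The map $\tau_v$ is induced by the difference of diagonal entries $\fb\to\Fp$, and is surjective because $\H^2(D_v,\bar\psi)=0$.

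For $q\in Q$, the character $\eta$ is rigid and the extension class lies in $\H^1(D_q,A(1))\cong A$. The condition is therefore smooth, with tangent space $\H^1(D_q,\Fp(1))=\ker X_q$.

In the remaining case, we are deforming a representation of an extension of $\hat{\Z}$ by a finite group of order prime to $p$. There are no obstructions, and $L_v=\H^1(D_v/I_v,W^{I_v})$.
\end{proof}

\subsection{Selmer groups and duality}\label{dualsn}

A \emph{Selmer structure} $\cM$ is a collection of subspaces $M_v\subset\H^1(D_v,W)$, almost all equal to the unramified subspace. Write $\Sel(\cM)\subset\H^1(K,W)$ for the classes lying in every $M_v$, and $\Sel^*(\cM)\subset\H^1(K,W^*)$ for those lying in every annihilator $M_v^{\perp}$. We use the following consequences of Poitou--Tate duality \cite[\S\S8.6--8.7]{NSW}.
\begin{itemize}
\item[(D1)] For $h\in\H^1(K,W)$ and $g\in\H^1(K,W^*)$, we have $\sum_v\langle h,g\rangle_v=0$.
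\item[(D2)] $\dim\Sel(\cM)-\dim\Sel^*(\cM)=\sum_v(\dim M_v-\dim\H^0(D_v,W))$, summing over all places.
\item[(D3)] If $\Sel(\cM)=\Sel^*(\cM)=0$, then localisation gives isomorphisms
\[
\H^1(K,W)\cong\bigoplus_v\H^1(D_v,W)/M_v,\qquad \H^1(K,W^*)\cong\bigoplus_v\H^1(D_v,W^*)/M_v^{\perp}.
\]
\end{itemize}

Let $\cL_Q:=(L_v)_v$ be the Selmer structure for deformations of type $Q$, with $L_v=0$ at infinite places. Since $\rb$ is odd, Lemma \ref{loclemma} and (D2) give
\begin{equation}\label{gweq}
\dim\Sel(\cL_Q)-\dim\Sel^*(\cL_Q)=2d-r_1-3r_2=r.
\end{equation}
Deformations of type $Q$ are represented by a coefficient ring $R_Q$ with tangent space $\Sel(\cL_Q)$. The local conditions being smooth, obstructions lie in the dual of $\Sel^*(\cL_Q)$, as in \cite[\S1]{Tay}. If that group vanishes, then $R_Q$ is a power series ring over $\Z_p$ in $r$ variables.

\section{Auxiliary primes and smooth families}\label{auxsn}

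\subsection{Images of deformations}

Let $F/K$ be the abelian extension cut out by $\chi$ and $\delta$. Since $\SL_2(\Fp)$ is perfect, $\rb(G_F)=\SL_2(\Fp)$. For $p\ge7$ we have $\H^i(\SL_2(\Fp),W)=0$ for $i=0,1$, by \cite[Lemma 2.48]{DDT}, so inflation and restriction give
\begin{equation}\label{vaneq}
\H^1(\Gal(F(\rb)/K),W)=\H^1(\Gal(F(\rb)/K),W^*)=0.
\end{equation}

The following is a form of a lemma of Boston \cite{Bos}.

\begin{lemma}\label{imagelemma}
Let $\rho$ be a deformation to $A$ such that every surjection $A\to\Fp[\eps]/\eps^2$ induces a non-zero class in $\H^1(K,W)$. Then $\rho(G_F)=\SL_2(A)$.
\end{lemma}
\begin{proof}
Let $H:=\rho(G_F)$, and let $\Gamma_i\subset\SL_2(A)$ be the congruence subgroup of level $\m_A^i$. For $i\ge1$ we have $\Gamma_i/\Gamma_{i+1}=W\otimes\m_A^i/\m_A^{i+1}$. Since $[W,W]=W$, taking commutators shows that it suffices for $H\cap\Gamma_1$ to surject onto $\Gamma_1/\Gamma_2$.

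Its image is an $\SL_2(\Fp)$-submodule, so has the form $W\otimes V$. If $V\ne\m_A/\m_A^2$, then there is a quotient $A'$ of $A$ of length $2$ such that the image of $H$ in $\SL_2(A')$ maps isomorphically to $\SL_2(\Fp)$. This is impossible for $A'=\Z/p^2$, by \cite[IV, \S3.4, Lemma 3]{Ser}. For $A'=\Fp[\eps]/\eps^2$, the induced class would vanish on $G_{F(\rb)}$, and hence be zero by \eqref{vaneq}.
\end{proof}

For a deformation $\rho$, write $F(\rho)$ for the fixed field of $\ker(\rho|_{G_F})$.

\begin{corollary}\label{injcor}
We have $\rho_0(G_F)=\SL_2(\Z_p)$, and restriction from $\H^1(K,W)$ to $\Hom(G_{F(\rho_0)},W)$ is injective.
\end{corollary}
\begin{proof}
Apply Lemma \ref{imagelemma} to $\rho_0$. For $h\ne0$, apply it to the deformation $(1+\eps h)\rho_0$ over $\Z_p[\eps]/(p\eps,\eps^2)$.
\end{proof}

\subsection{Choosing primes}

\begin{proposition}\label{chebprop}
Let $\rho$ be a finitely ramified deformation to $A$ with $\rho(G_F)=\SL_2(A)$. Take finitely many classes $h_i\in\H^1(K,W)$ whose restrictions to $G_{F(\rho)}$ are linearly independent, and finitely many linearly independent classes $g_j\in\H^1(K,W^*)$.

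For any $y\in\m_A$, any open ideal $J\subset\m_A$ and any $a_i,b_j\in\Fp$, there are infinitely many auxiliary primes $q$, at which $\rho$ and all these classes are unramified, with
\[
x_q(\rho)\equiv y\bmod J,\qquad X_q(h_i)=a_i,\qquad X_q^*(g_j)=b_j.
\]
\end{proposition}
\begin{proof}
Write $\Omega:=F(\rho)$. The group $\Gal(\Omega/F(\rb))=\Gamma_1$ is filtered by sums of copies of $W$, so admits no non-zero $G_K$-equivariant homomorphism to $W^*$. With \eqref{vaneq}, this gives $\H^1(\Gal(\Omega/K),W^*)=0$, so the $g_j$ remain independent on $G_{\Omega}$. As $W$ and $W^*$ are absolutely irreducible and not isomorphic, the homomorphism
\[
((h_i)_i,(g_j)_j)\co G_{\Omega}\to\bigoplus_iW\oplus\bigoplus_jW^*
\]
is surjective.

Since $\rho(G_F)=\SL_2(A)$, there is an element $\sigma\in\sigma_0^2G_F$ with
\[
\rho(\sigma)=\delta(\sigma_0)\,\diag(t,t^{-1}),\qquad t:=2(1+y)^{1/2}.
\]
It has $\chi(\sigma)=4$. Fix cocycles representing our classes. Multiplying $\sigma$ by an element of $G_{\Omega}$, we can arrange that $X(h_i(\sigma))=a_i$ and $X^*(g_j(\sigma))=b_j$. Now apply Chebotarev's theorem to a finite quotient of $G_K$ through which the cocycles, $\rho\bmod J$ and $\chi\bmod J$ all factor.
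\end{proof}

\subsection{Admissible sets}\label{admsn}

Fix an integer $n\ge1$, and write $\fa:=(p^n,x_1,\dots,x_r)\subset\Lambda$.

\begin{lemma}\label{startlemma}
There exist a finite set $Q_0$ of auxiliary primes, and further auxiliary primes $\fr_1,\dots,\fr_r$, all satisfying $x_q(\rho_0)\equiv0\bmod p^n$, such that $\Sel^*(\cL_{Q_0})=0$ and $(X_{\fr_i})_i\co\Sel(\cL_{Q_0})\to\Fp^r$ is an isomorphism.
\end{lemma}
\begin{proof}
Start with $Q=\emptyset$. If $\Sel^*(\cL_Q)$ contains $g\ne0$, then $\Sel(\cL_Q)$ contains some $h\ne0$ by \eqref{gweq}. Corollary \ref{injcor} and Proposition \ref{chebprop} give a new prime $q$ with $x_q(\rho_0)\equiv0\bmod p^n$ and $X_q(h)=X_q^*(g)=1$.

For $g'\in\Sel^*(\cL_{Q\cup\{q\}})$, (D1) and \eqref{paireq} give $0=\langle h,g'\rangle_q=Y_q^*(g')$, so $g'\in\Sel^*(\cL_Q)$. Moreover $X^*_q(g')=0$, since $L_q^{\perp}=\ker X_q^*$. The dual Selmer group has thus become strictly smaller, and repetition gives $Q_0$.

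Now $\Sel(\cL_{Q_0})$ has dimension $r$. Applying Proposition \ref{chebprop} to a basis gives the $\fr_i$.
\end{proof}

We fix these choices.

\begin{definition}
For a finite set $Q$ of auxiliary primes containing none of the $\fr_i$, let $\cM_Q$ be obtained from $\cL_Q$ by replacing the condition at each $\fr_i$ with $0$. Say that $Q$ is \emph{admissible} if $\Sel(\cM_Q)=0$.
\end{definition}

\begin{lemma}\label{admlemma}
If $Q$ is admissible, then $\Sel^*(\cM_Q)=0$, and there is a deformation $\rho_Q$ of type $Q$ to $\Lambda$ with the following properties:
\begin{enumerate}
\item for each ideal $J\subset\m$, the reduction $\rho_Q\bmod J$ is the unique deformation $\rho$ of type $Q$ to $\Lambda/J$ with $x_{\fr_i}(\rho)=x_i$ for all $i$;
\item $\rho_Q(G_F)=\SL_2(\Lambda)$.
\end{enumerate}
The set $Q_0$ is admissible, and $\rho_{Q_0}\equiv\rho_0\bmod\fa$.
\end{lemma}
\begin{proof}
The right-hand side of (D2) is $0$ for $\cM_Q$, so $\Sel^*(\cM_Q)=0$. Its subspace $\Sel^*(\cL_Q)$ also vanishes, so $R_Q$ is a power series ring in $r$ variables. By \eqref{xeq} and admissibility, the map $\Lambda\to R_Q$ sending $x_i$ to $x_{\fr_i}$ of the universal deformation is bijective on tangent spaces, hence an isomorphism. Take $\rho_Q$ to be the universal deformation. Then (1) is the universal property, and (2) follows from Lemma \ref{imagelemma}.

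Finally, $Q_0$ is admissible by Lemma \ref{startlemma}, which also shows that $\rho_0\bmod p^n$ has type $Q_0$ and has all $x_{\fr_i}$ equal to $0$. Now apply (1) with $J=\fa$.
\end{proof}

\section{Linking numbers and approximation of families}\label{linksn}

\subsection{Linking numbers}

Fix an admissible set $Q$. Call an auxiliary prime \emph{new} if it lies outside $Q\cup\{\fr_1,\dots,\fr_r\}$. Write $Z:=\bigoplus_{v\in S_p}\Hom(D_v,\Fp)$, and let $\tau\co\bigoplus_{v\in S_p}L_v\to Z$ be the surjection given by Lemma \ref{loclemma}.

\begin{definition}
For a new prime $q$, (D3) gives a unique class $h_q\in\H^1(K,W)$ which satisfies $\cM_Q$ away from $q$ and has $Y_q(h_q)=1$. Likewise, there is a unique $g_q\in\H^1(K,W^*)$ which satisfies the dual conditions away from $q$ and has $Y_q^*(g_q)=1$. For new primes $q,q'$, possibly equal, define
\[
\lk(q,q'):=X_q(h_{q'})\in\Fp.
\]
\end{definition}

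\begin{lemma}\label{linklemma}
Take a finite set $P$ of new primes, $z\in Z$, $y\in\m$ and an open ideal $J\subset\m$. There is a new prime $q'\notin P$ with
\[
x_{q'}(\rho_Q)\equiv y\bmod J,\qquad\tau(h_{q'})=z,
\]
for which the numbers $\lk(q,q')$ and $\lk(q',q)$, for $q\in P$, take any prescribed values.
\end{lemma}
\begin{proof}
For distinct new primes $q,q'$, applying (D1) to $h_{q'}$ and $g_q$ gives
\[
\lk(q,q')=-X^*_{q'}(g_q),\qquad\text{while}\qquad\lk(q',q)=X_{q'}(h_q).
\]

Choose a basis $\{\lambda_j\}$ of the dual of $Z$. By local duality, $\lambda_j\circ\tau$ is given by pairing with an element of $\bigoplus_{v\in S_p}\H^1(D_v,W^*)/L_v^{\perp}$. By (D3), this element comes from a class $g_j\in\H^1(K,W^*)$ satisfying the dual conditions of $\cM_Q$ outside $S_p$. Applying (D1) to $h_{q'}$ and $g_j$ gives
\[
\lambda_j(\tau(h_{q'}))=-X^*_{q'}(g_j).
\]

It remains to check the hypotheses of Proposition \ref{chebprop} for $\rho_Q$. The classes $g_j$ and $g_q$, for $q\in P$, are linearly independent, as their images under (D3) are. A non-trivial combination of the $h_q$ is ramified at some $q\in P$, whereas $F(\rho_Q)/K$ is unramified there. The $h_q$ thus remain independent on $G_{F(\rho_Q)}$.
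\end{proof}

\begin{lemma}\label{matrixlemma}
Let $J'\subset J\subset\m$ be open ideals, with $J/J'$ of length one, generated by $\eps$. Let $P$ be a finite set of new primes such that $x_q(\rho_Q)\equiv-\eps\bmod J'$ for all $q\in P$, and such that the matrix $(\lk(q,q'))_{q,q'\in P}$ is invertible. Then $Q\cup P$ is admissible, and
\[
\rho_{Q\cup P}\equiv(1+\eps h_P)\rho_Q\bmod J',
\]
where $h_P$ is the unique combination of $\{h_q\}_{q\in P}$ with $X_q(h_P)=1$ for all $q\in P$.
\end{lemma}
\begin{proof}
By (D3), the classes satisfying $\cM_Q$ away from $P$ are the combinations of the $h_q$. Such a class lies in $\Sel(\cM_{Q\cup P})$ when it is killed by $X_q$ for all $q\in P$, so invertibility gives admissibility.

Set $\rho:=(1+\eps h_P)\rho_Q\bmod J'$. Away from $P$, this satisfies the local conditions of type $Q$. Since $h_P$ is locally trivial at $\fr_i$, we have $x_{\fr_i}(\rho)=x_i$. For $q\in P$, let $c$ be the unramified local class with $X_q(c)=1$. By \eqref{xeq}, the local deformation $(1+\eps c)\rho_Q \bmod J'$ has $x_q=0$, so is equivalent to $\eta\chi\oplus\eta$. It differs from $\rho|_{D_q}$ by the class $h_P-c\in\ker X_q=L_q$. Thus $\rho$ has type $Q\cup P$, and Lemma \ref{admlemma}(1) completes the proof.
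\end{proof}

\subsection{Approximation}

Lemma \ref{linklemma} says nothing about the numbers $\lk(q,q)$. The next argument works whatever they are.

\begin{proposition}\label{stepprop}
For $Q,J,J',\eps$ as above and any $z=(z_v)_v\in Z$, there is an admissible set $Q'\supset Q$ with $\rho_{Q'}\equiv\rho_Q\bmod J$ and
\[
\psi_v(\rho_{Q'})\equiv(1+\eps z_v)\,\psi_v(\rho_Q)\bmod J'\qquad\text{for all }v\in S_p.
\]
\end{proposition}
\begin{proof}
Using Lemma \ref{linklemma}, choose successively $(p-1)^2$ pairs $\{q,q'\}$ of new primes, all distinct, such that:
\begin{itemize}
\item every chosen prime $q$ has $x_q(\rho_Q)\equiv-\eps\bmod J'$ and $\tau(h_q)=z$;
\item within each pair, $\lk(q,q')=\lk(q',q)=1$;
\item primes from different pairs have linking number $0$ in both orders.
\end{itemize}
From each pair we extract a set $B$ with invertible linking matrix. If one of its primes $q$ has $s:=\lk(q,q)\ne0$, take $B=\{q\}$, so that $h_B=s^{-1}h_q$. Otherwise take $B=\{q,q'\}$; the matrix is then $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, and $h_B=h_q+h_{q'}$. In either case $\tau(h_B)=c_Bz$, where $c_B\in\Fp^{\times}$ is $s^{-1}$ or $2$ respectively.

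Some value $c$ occurs as $c_B$ for at least $p-1$ of the pairs. Take $1\le j\le p-1$ with $jc=1$ in $\Fp$, and let $P$ be the union of $j$ of these sets $B$. Its linking matrix is block diagonal and invertible, and $h_P=\sum_Bh_B$, so $\tau(h_P)=z$. By Lemmas \ref{matrixlemma} and \ref{loclemma}, we may take $Q':=Q\cup P$.
\end{proof}

\begin{theorem}\label{approxthm}
Let $\rho_0$ be suitable, take $N\ge n\ge1$, and set $\fa=(p^n,x_1,\dots,x_r)$. For each $v\in S_p$, let $\psi_v\co D_v\to\Lambda^{\times}$ be any character congruent to $\psi_v(\rho_0)$ modulo $\fa$. Then there is a finitely ramified, nearly ordinary representation $\rho_Q\co G_K\to\GL_2(\Lambda)$, with determinant $\det\rho_0$ and image containing $\SL_2(\Lambda)$, such that
\[
\rho_Q\equiv\rho_0\bmod\fa,\qquad\psi_v(\rho_Q)\equiv\psi_v\bmod\m^N\quad\text{for all }v\in S_p.
\]
\end{theorem}
\begin{proof}
Choose a chain of ideals from $\fa$ down to $\m^N$ with successive quotients of length one, and start from $Q_0$. Let $J\supset J'$ be consecutive terms. If $Q$ is admissible and $\psi_v(\rho_Q)\equiv\psi_v\bmod J$, then the ratio $\psi_v/\psi_v(\rho_Q)$ has the form $1+\eps z_v$ modulo $J'$, with $z_v\in\Hom(D_v,\Fp)$. Proposition \ref{stepprop} then gives the congruence modulo $J'$, without changing the deformation modulo $\fa$. The claim about the image is Lemma \ref{admlemma}(2).
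\end{proof}

\section{Infinitesimally classical deformations}\label{classicalsn}

From now on, assume that $K$ is not totally real, so $r\ge r_1+1$.

\subsection{Prescribing the direction}

\begin{theorem}\label{dirthm}
Let $\rho_0$ be suitable and $n\ge1$. Take a non-zero vector $w\in\Q_p^{S_p}$, a set $\Sigma\subset S_p$ of $r_1$ places, and elements $k_v\in\Z_p$ with $(1+p)^{k_v}\equiv u_v(\rho_0)\bmod p^n$ for all $v\in S_p$. Then there is a finitely ramified, nearly ordinary $\rho\co G_K\to\GL_2(\Z_p)$ such that:
\begin{enumerate}
\item $\det\rho=\det\rho_0$, $\rho\equiv\rho_0\bmod p^n$, and the image of $\rho$ contains $\SL_2(\Z_p)$;
\item $k_v(\rho)=k_v$ for $v\in\Sigma$, and $k_v(\rho)$ is as close as desired to $k_v$ for $v\notin\Sigma$;
\item $\rho$ has a first-order deformation of infinitesimal weight $w$.
\end{enumerate}
\end{theorem}
\begin{proof}
We may rescale so that $w\in\Z_p^{S_p}$. We first write down a model for the weight map.

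Choose an $r$-dimensional subspace $T\subset\Q_p^{S_p}$ containing $w$ and the co-ordinate vectors indexed by $\Sigma$. Choose a linear map $A\co\Q_p^r\to\Q_p^{S_p}$, with integral entries and image $T$, such that $Ae_1=w$. Its composite $A_{\Sigma}$ with projection to $\Q_p^{\Sigma}$ is surjective. Hence $\ker A_{\Sigma}$ and $\Q_p^{S_p}/T$ both have dimension $r_2$, and we can choose a linear map $C\co\Q_p^r\to\Q_p^{S_p}$, with integral entries, inducing an isomorphism between them. Set
\[
f(x):=Ax+x_1Cx-\tfrac12x_1^2Ce_1,\qquad u^0_v:=(1+p)^{k_v}\bigl(1+f_v+\tfrac12f_v^2\bigr)\in1+\m.
\]
Then $\partial f/\partial x_1=w+Cx$, and $\log u^0_v=k_v\log(1+p)+f_v$ up to terms of degree at least $3$.

For any $u=(u_v)_v\in(1+\m)^{S_p}$, define
\[
\Phi_u\co(p\Z_p)^r\times\Z_p^r\to\Z_p^{S_p}\times\Z_p^{\Sigma}
\]
by
\[
\Phi_u(x,\xi):=\Bigl(\bigl(\textstyle\sum_i\xi_i\,\frac{\partial\log u_v}{\partial x_i}(x)-w_v\bigr)_{v\in S_p},\ \bigl(\log u_v(x)-k_v\log(1+p)\bigr)_{v\in\Sigma}\Bigr).
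\]
The source and target have the same dimension, because $d+r_1=2r$. We have $\Phi_{u^0}(0,e_1)=0$, and the derivative at this point is
\[
(\dot x,\dot\xi)\mapsto(A\dot\xi+C\dot x,\ A_{\Sigma}\dot x).
\]
A vector in its kernel has $\dot x\in\ker A_{\Sigma}$ and $C\dot x\in T$, so $\dot x=0$, and then $\dot\xi=0$. The derivative is therefore invertible over $\Q_p$.

Let $\psi_v$ be the product of $\psi_v(\rho_0)$ with the character which factors through the projection of $\chi$ to $1+p\Z_p$ and sends $\gamma_v$ to $u_v^0/u_v(\rho_0)\in1+\fa$. Apply Theorem \ref{approxthm} to these characters, and set $u_v:=u_v(\rho_Q)$, so that $u\equiv u^0\bmod\m^N$. In the variables $x/p$ and $\xi$, the maps $\Phi_u$ and $\Phi_{u^0}$ are given by restricted power series over $\Z_p$, and these are congruent modulo $p^{N-1}$. As $\Phi_{u^0}$ does not depend on $N$, Hensel's lemma shows that for large $N$ the map $\Phi_u$ has a zero $(x^*,\xi^*)$ at which its derivative is invertible over $\Q_p$. This zero tends to $(0,e_1)$ as $N\to\infty$.

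Let $\rho$ be the specialisation of $\rho_Q$ at $x^*$. For large $N$ it satisfies (1) and (2). Specialising instead at $x^*+\eps\log(1+p)\xi^*$ gives the first-order deformation required for (3).
\end{proof}

\subsection{Excluding descent}

Let $\tilde K$ be the Galois closure of $K$ over $\Q$. The prime $p$ splits completely in $\tilde K$ too.

\begin{lemma}\label{desclemma}
Let $\rho\co G_K\to\GL_2(\Z_p)$ be odd and nearly ordinary, with image containing $\SL_2(\Z_p)$. Assume that $k_v(\rho)\ne\pm k_{v'}(\rho)$ for all distinct $v,v'\in S_p$. Then $\rho|_{G_{\tilde K}}$ is absolutely irreducible and satisfies neither conclusion of the conjecture.
\end{lemma}
\begin{proof}
The group $\rho(G_{\tilde K})$ contains an open subgroup of $\SL_2(\Z_p)$. It is therefore absolutely irreducible, and its projective image is not dihedral and has trivial centraliser in $\mathrm{PGL}_2$.

Suppose that a twist of $\rho|_{G_{\tilde K}}$ is the restriction of a representation $\rho'$ of $G_{K'}$, for a subfield $K'\subset\tilde K$. Take $\sigma\in\Gal(\tilde K/K')$ and a place $\tilde v\mid p$ of $\tilde K$. The trace-free adjoint representations of $\rho$ at $\tilde v$ and $\sigma\tilde v$ are then isomorphic as representations of $G_{\Q_p}$. Their constituents are $1$ and $\psi^{\pm1}$, so the weights at these two places agree up to sign. By hypothesis, $\tilde v$ and $\sigma\tilde v$ lie over the same place of $K$. Since $\Gal(\tilde K/\Q)$ acts freely on the places above $p$, we get $\sigma\in\Gal(\tilde K/K)$. Thus $K\subset K'$, and $K'$ is not totally real.

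After conjugation, the projectivisations of $\rho'$ and $\rho|_{G_{K'}}$ agree on the normal subgroup $G_{\tilde K}$. Its image has trivial centraliser, so they agree on all of $G_{K'}$. Hence $\rho'$ is odd at every real place of $K'$.
\end{proof}

\subsection{Counterexamples}

\begin{corollary}\label{maincor}
Let $K$ be a number field which is not totally real, and let $p\ge7$ split completely in $K$. For every non-zero $w\in\Q^{S_p}$, there is a finitely ramified, nearly ordinary $\rho\co G_K\to\GL_2(\Z_p)$ such that:
\begin{enumerate}
\item $\rho$ has cyclotomic determinant, and its image contains $\SL_2(\Z_p)$;
\item $\rho$ is de Rham at any $r_1$ prescribed places above $p$;
\item $\rho$ has a first-order deformation of infinitesimal weight $w$;
\item $\rho|_{G_{\tilde K}}$ is a counterexample to \cite[Conjecture 1.3]{CM}.
\end{enumerate}
\end{corollary}
\begin{proof}
Apply Theorem \ref{dirthm} to the representation of Example \ref{ellex}, with $n=1$, taking the $k_v$ to be distinct integers greater than $1$ and congruent to $1$ modulo $2(p-1)$. This gives (1) and (3).

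For $v\in\Sigma$, we have $\psi_v(\rho)|_{I_v}=\chi^{k_v}$. Since $\det\rho=\chi$, comparison with $\rb$ shows that $I_v$ acts by $\chi^{(1+k_v)/2}$ on the stable line and by $\chi^{(1-k_v)/2}$ on the quotient. Thus $\rho|_{D_v}$ is ordinary, hence semistable by \cite{PR}, which gives (2).

If the remaining weights are close enough to the $k_v$, then Lemma \ref{desclemma} applies. The restriction of our first-order deformation to $G_{\tilde K}$ has as its infinitesimal weight the pullback of $w$, which is rational and non-zero. This gives (4).
\end{proof}

\begin{examples}\label{finalex}\
\begin{enumerate}
\item Take $K$ imaginary quadratic, for instance $K=\Q(\sqrt{-3})$ with $p=7$, and $w=(1,1)$. We obtain a representation with large image which deforms in the parallel direction, although no twist of it descends to $\Q$.

\item Take $K$ of degree $d$ with exactly one complex place. The counterexample over $\tilde K$ is then de Rham at a proportion at least $1-2/d$ of the places above $p$, and its infinitesimal weight can again be taken parallel.

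\item Take $K$ Galois, and any suitable $\rho_0$, geometric or not. For each $n$, we can choose the $k_v$ in Theorem \ref{dirthm} to be distinct up to sign. So for every rational direction $w$, the representation $\rho_0$ is a $p$-adic limit of counterexamples deforming in the direction $w$.
\end{enumerate}
\end{examples}

As in \cite[\S1]{CM}, we have allowed first-order deformations to ramify in a finite set of places containing those where $\rho$ ramifies. Forbidding new ramification does not rescue the conjecture.

\begin{corollary}
Let $K/\Q$ be Galois and not totally real, with $p\ge7$ completely split. There are a nearly ordinary family $\rho_Q\co G_K\to\GL_2(\Lambda)$ and a non-empty open set $U\subset(p\Z_p)^r$ with the following property. For a dense set of $x\in U$, the specialisation at $x$ satisfies neither conclusion of the conjecture, but has an infinitesimally classical deformation whose restriction to $I_v$ is a trivial deformation for every finite $v\nmid p$.
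\end{corollary}
\begin{proof}
Take the family underlying Corollary \ref{maincor}. Here $r_1=0$, so $\Sigma=\emptyset$. The map $\Phi_u$ from the proof of Theorem \ref{dirthm} is a local homeomorphism at $(x^*,\xi^*)$. The pairs $(x,\xi)$ for which $\Phi_u(x,\xi)+w$ is a non-zero rational vector are therefore dense near that point. So for a small neighbourhood $U$ of $x^*$, the specialisations with infinitesimally classical deformations are dense in $U$, and Lemma \ref{desclemma} applies throughout $U$.

At finite places outside $S_p\cup Q$, inertia acts on $\rho_Q$ through a finite group, so its action deforms trivially. At $q\in Q$, a generator of the pro-$p$ quotient of inertia acts in some basis by $\left(\begin{smallmatrix}1&m_q\\0&1\end{smallmatrix}\right)$, with $m_q\in\Lambda$. The deformation of $I_q$ is trivial if $m_q=0$. It is also trivial if $m_q(x)\ne0$, by conjugating with a diagonal matrix. It thus suffices to discard from $U$ the zeros of the finitely many non-zero series $m_q$, which form a closed nowhere dense set.
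\end{proof}

\end{document}
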